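\documentclass{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Hermitian operators and contractive projections on complex Banach lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be the range of a (not necessarily positive) contractive projection on a complex Banach lattice $X$. We show that the hermitian operators on $E$ form the self-adjoint part of a $C^*$-algebra. As an application, we prove that $E^*$ is always isometric to a Banach lattice, and that so is $E$ if $X$ has order continuous norm or if $E$ contains no copy of $c_0$. This settles the contractive, complex form of the complemented subspace problem for order continuous lattices, which Kalton and Wood solved in 1976 in the atomic case. We also show that a complex Banach space has Gordon--Lewis local unconditional structure with constant one exactly when its dual is isometric to a Banach lattice.
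\end{abstract}

\maketitle

\section{Introduction}

This paper answers the following question, which is the isometric form of the complemented subspace problem for Banach lattices (see the surveys \cite{Ran,HT} for background).

\begin{question}\label{mainq}
Let $E$ be the range of a contractive projection on a complex Banach lattice $X$. If the norm of $X$ is order continuous, must $E$ be isometric to a Banach lattice? For arbitrary $X$, must $E^*$ be isometric to a Banach lattice?
\end{question}

The subject goes back to Douglas \cite{Douglas} and Ando \cite{Ando}, whose results, completed by Tzafriri \cite{Tz}, show that a contractively complemented subspace of an $L_p$-space is isometric to an $L_p$-space. Contractive projections on spaces of continuous functions were described by Lindenstrauss and Wulbert \cite{LW} and by Friedman and Russo \cite{FR}. Their ranges need not be lattices (see Example \ref{exam}), which is why Question \ref{mainq} has two parts. The range of a \emph{positive} contractive projection is always a Banach lattice \cite[Chapter III]{Sch}.

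The closest earlier result is due to Kalton and Wood \cite{KW}. They proved that a contractively complemented subspace of a complex space with a $1$-unconditional basis again has such a basis. Benyamini, Flinn and Lewis \cite{BFL} showed that this fails for real scalars, and the isomorphic version of the problem for lattices has a negative answer over both fields \cite{HMST}. The proof of Kalton and Wood compresses the coordinate projections to $E$ and studies the resulting hermitian operators of rank one. Such operators are not available when $X$ has no atoms. For nonatomic lattices and general contractive projections, the positive answers known to us concern particular spaces, such as $L_p$ or the Hilbert-valued spaces $L_p(H)$ treated by Raynaud \cite{Ray}.

Our main result answers both parts of Question \ref{mainq}.

\begin{theorem}\label{Theorem1}
Let $E$ be the range of a contractive projection on a complex Banach lattice $X$.
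\begin{enumerate}
\item The dual $E^*$ is isometric to a complex Banach lattice.
\item If $X$ has order continuous norm, or if $E$ contains no isomorphic copy of $c_0$, then $E$ is isometric to a complex Banach lattice with order continuous norm.
\end{enumerate}
\end{theorem}

No separability or smoothness is assumed, and the projection need not be regular.

Our use of hermitian operators is motivated by the work of Huang and Sukochev \cite{HS} on isometries of symmetric operator spaces, which develops an idea of Lumer \cite{Lumer}. They test a hermitian operator against support functionals and find that it is governed by a $C^*$-algebra, whatever the norm. The isometric problem is then solved in a von Neumann algebra, by looking at those hermitian operators whose squares are hermitian. In our setting no operator algebra is given in advance. The next theorem produces one.

\begin{theorem}\label{Theorem2}
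Let $E$ be the range of a contractive projection on a complex Banach lattice. Then the square of every hermitian operator on $E$ is hermitian. Consequently, the hermitian operators on $E$ form the self-adjoint part of a $C^*$-algebra under the operator norm.
\end{theorem}

Hermitian operators on complex Banach lattices themselves were studied by Kalton \cite{Kalton}, and we claim no novelty for the case $E=X$. The difficulty for a subspace is that $E$ is not invariant under the unimodular multipliers of $X$.

The main ingredient of the proof of Theorem \ref{Theorem2} is a comparison of zeros. Let $T$ be hermitian and let $\varphi$ be a support functional of $x$. At almost every point of a suitable measure space, the orbits $e^{izT}x$ and $\varphi e^{-izT}$ become scalar entire functions $F$ and $G$, and $FG\ge 0$ on the real line. A perturbation argument shows that, unless one of them vanishes identically, the zeros of $G$ are exactly the complex conjugates of the zeros of $F$. Hence $G$ is a positive multiple of $\overline F$ on the real line, and $\varphi(T^2x)\ge0$ follows.

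To deduce Theorem \ref{Theorem1}, we compress the centre of $X$ to the subspace, as Kalton and Wood did. We then show that every vector has an abelian support projection in the von Neumann algebra spanned by the hermitian operators. Finally, in Section \ref{s:lust} we characterize the complex spaces which have local unconditional structure with constant one.

\section{Preliminaries}

All Banach spaces are complex, and all isometries are linear.

\subsection{Complex Banach lattices}
We refer to \cite{Sch,MN} for the following facts. Let $X$ be a complex Banach lattice. For $u\in X_+$, the ideal $X_u=\{h\in X: |h|\le Cu \text{ for some } C\}$ is lattice isomorphic to a space $C(K)$, with $u$ corresponding to $1$. Products and continuous functions of elements of $X_u$ are computed in $C(K)$. A linear map from $C(K)$ to $L_\infty(\nu)$ which preserves the unit and the modulus is a $*$-homomorphism. For $\theta\in X^*$ and $h\in X_+$, we have $|\theta|(h)=\sup\{|\theta(k)|:|k|\le h\}$.

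Suppose that $X$ is Dedekind complete. Its \emph{centre} $Z(X)$ consists of the operators $g$ such that $|gh|\le C|h|$ for some $C$ and all $h$. It is a commutative unital $C^*$-algebra under the operator norm, and its projections are the band projections. If $|k|\le C|h|$, then $k=gh$ for some $g\in Z(X)$. Every dual lattice $X^*$ is Dedekind complete, and the elements of $X$ are order continuous functionals on it.

The norm of $X$ is \emph{order continuous} if and only if every order bounded increasing sequence converges, if and only if order intervals are weakly compact. In this case $X$ is Dedekind complete, $X$ is an ideal in $X^{**}$, all bounded functionals are order continuous, and order bounded disjoint sequences tend to zero in norm.

\subsection{Hermitian operators and operator algebras}
A \emph{norming pair} of a Banach space $E$ is a pair $(x,\varphi)\in E\times E^*$ with $x\neq0$, $\norm{\varphi}=1$ and $\varphi(x)=\norm x$. Two norming pairs always satisfy
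\begin{equation}\label{mono}
\re\varphi_1(x_1-x)\ \ge\ \norm{x_1}-\norm{x}\ \ge\ \re\varphi(x_1-x).
\end{equation}
A vector $x\ne0$ is a \emph{smooth point} of a closed subspace $E_0\ni x$ if all its support functionals agree on $E_0$. By Mazur's theorem, smooth points are dense in every separable space \cite[Theorem 1.20]{Phelps}.

An operator $T\in B(E)$ is \emph{hermitian} if $\varphi(Tx)\in\mathbb R$ for all norming pairs. Equivalently, $e^{itT}$ is an isometry for all real $t$; equivalently, $\norm{1+itT}\le 1+o(|t|)$ as $t\to0$ in $\mathbb R$. We write $H(E)$ for the real space of hermitian operators and put
$$\cA(E)=H(E)+iH(E).$$
This space is norm closed. If $S,T\in H(E)$, then $i(ST-TS)\in H(E)$ and $T^*\in H(E^*)$. The Vidav--Palmer theorem states that a unital Banach algebra spanned by its hermitian elements is a $C^*$-algebra under the given norm, with these elements as its self-adjoint part. See \cite{BD} for all of this.

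We need two facts on von Neumann algebras.
\begin{enumerate}
\item[(V1)] Suppose that the unit ball of a $C^*$-algebra is compact for the topology induced by a separating space of bounded functionals. Then the algebra is a von Neumann algebra, these functionals are normal, and the given topology is the weak$^*$ topology on the ball. This combines the Dixmier--Ng theorem \cite{Ng} with Sakai's theorem \cite[Theorem III.3.5]{Tak}.
\item[(V2)] A bounded set of normal functionals on a von Neumann algebra is relatively weakly compact if it tends to zero uniformly on every sequence of projections $p_n\downarrow0$ (Akemann; see \cite[Theorem III.5.4]{Tak}).
\end{enumerate}

\subsection{Entire functions}
For an entire function $f$, put $f^\#(z)=\overline{f(\bar z)}$.

\begin{lemma}\label{entire}
Let $F,G$ be nonzero entire functions of exponential type such that $FG\ge0$ on $\mathbb R$ and
$$\int_{\mathbb R}\frac{|F(t)|+|G(t)|}{1+t^2}\,dt<\infty .$$
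If $G/F^\#$ and $F/G^\#$ are entire, then $G=\rho F^\#$ for a constant $\rho>0$.
\end{lemma}

\begin{proof}
The functions $G$ and $F^\#$ have the same zeros, with multiplicities. By Hadamard's factorization theorem, $G(z)=e^{a+bz}F^\#(z)$. Since $FG\ge0$ on $\mathbb R$, we have $e^a>0$ and $b\in\mathbb R$. A nonzero entire function $f$ of exponential type with $\int\log^+|f(t)|\,(1+t^2)^{-1}dt<\infty$ satisfies $\int\big|\log|f(t)|\big|\,(1+t^2)^{-1}dt<\infty$ \cite[Section III.G]{Koosis}. Applying this to $F$ and $G$, we see that $|bt|/(1+t^2)$ is integrable. Hence $b=0$.
\end{proof}

\section{Hermitian operators}

In this section $P$ is a contractive projection on a complex Banach lattice $X$, $E=P(X)$, and $T\in H(E)$. We identify $\varphi\in E^*$ with $\varphi P\in X^*$. Thus $E^*$ is the range of the contractive projection $P^*$ on $X^*$, and everything proved for $(E,T)$ applies also to $(E^*,T^*)$.

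\begin{definition}
A \emph{chart} for a norming pair $(x,\varphi)$ consists of a vector $u\in X_+$ (the \emph{unit}), a number $c\ge1$, a finite measure space $(\Omega,\nu)$, functions $g_n\in L_\infty(\nu)$, and a linear, modulus preserving map $h\mapsto\hat h$ from $X_u$ to $L_\infty(\nu)$ with $\hat u=1$ and with range dense in $L_1(\nu)$. We require that, for all $n\ge0$ and $h\in X_u$,
$$|T^nx|\le c^nu,\qquad |g_n|\le c^n,\qquad \varphi(T^nPh)=\int \hat h\,g_n\,d\nu .$$
\end{definition}

Charts exist, with units as large as we please. Indeed, take $c>\max\{1,\norm T\}$, any $u\ge\sum_nc^{-n}|T^nx|$, and $\psi=\sum_nc^{-n}|\varphi T^nP|\in X^*_+$. Write $X_u=C(K)$, let $\nu$ be the Radon measure on $K$ representing $\psi$, and let $g_n$ be the density of the measure representing $\varphi T^nP$. We call such a chart \emph{canonical}.

Given a chart, suppose that $w\in E$ satisfies $|T^nw|\le Cb^nu$ for some $C,b$ and all $n$. We put
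$$F_w(z)=\sum_{n\ge0}\frac{(iz)^n}{n!}\,\widehat{T^nw},\qquad F=F_x,\qquad G(z)=\sum_{n\ge0}\frac{(-iz)^n}{n!}\,g_n .$$
At almost every $\omega\in\Omega$, these are entire functions of exponential type. We usually omit $\omega$. Note that $F_w$ is linear in $w$ and that $F_{iTw}=F_w'$.

\begin{lemma}\label{basic}
In any chart, the following statements hold.
\begin{enumerate}
\item The functions $\hat v$ with $|v|\le u$ are $L_1(\nu)$-dense in the unit ball of $L_\infty(\nu)$.
\item If $\theta\in X^*$ and $g\in L_\infty(\nu)$ satisfy $\theta(h)=\int\hat hg\,d\nu$ on $X_u$, then $\int|\hat hg|\,d\nu\le\norm\theta\norm h$ for $h\in X_u$.
\item At almost every $\omega$, we have $FG\ge0$ on $\mathbb R$. In particular,
\begin{equation}\label{sym}
FG=F^\#G^\# .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), approximate by functions $\hat h$ and compose with the radial retraction onto the closed unit disc. If $|v|\le u$, then the product $vh\in X_u$ satisfies $|vh|\le|h|$. Thus $|\int\hat v\hat hg\,d\nu|\le\norm\theta\norm h$, and (2) follows from (1).

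For real $t$, the function $F(t)$ is the image of $e^{itT}x$, and $G(t)$ represents the norm one functional $\varphi e^{-itT}P$. By (2),
$$\int|F(t)G(t)|\,d\nu\le\norm x=\varphi(x)=\int F(t)G(t)\,d\nu .$$
Hence $F(t)G(t)\ge0$ almost everywhere. We obtain (3) by taking rational $t$ and using continuity.
\end{proof}

Our aim is to show that $G/F^\#$ has no poles. We first construct vectors in $E$ which detect them.

Fix a norming pair $(x,\varphi)$ and a chart for it, and write $X_u=C(K)$. The set
$$\cK=\Big\{\sum_{n\ge0}a_n\frac{(iz)^n}{n!}:\ |a_n|\le c^n\Big\}$$
is compact and metrizable in the topology of locally uniform convergence. Taking $a_n=(T^nx)(\kappa)$ defines a continuous map $\kappa\mapsto f_\kappa$ from $K$ to $\cK$. Fix an open disc $D$, a number $\eta>0$ and an integer $l\ge0$. Put $r=\max_{z\in\overline D}|z|$ and
$$\cK(D,\eta)=\{f\in\cK:\ |f^\#|\ge\eta\text{ on }\partial D\}.$$
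Let $|v|\le u$, and let $\chi:\cK\to[0,1]$ be continuous and vanish outside $\cK(D,\eta)$. Define $h(z)\in X_u$ for $z\in\partial D$, and the \emph{test vector} $y(v,\chi)\in E$, by
$$h(z)(\kappa)=\frac{v(\kappa)\chi(f_\kappa)}{f^\#_\kappa(z)},\qquad y(v,\chi)=\oint_{\partial D}z^l\,e^{-izT}Ph(z)\,dz .$$
Here $h(z)(\kappa)=0$ when $\chi(f_\kappa)=0$. The letter $C$ will denote constants depending only on $u,T,D,\eta$ and $l$. Since $|h(z)|\le u/\eta$, we have $\norm{y(v,\chi)}\le C$.

Now let $(x_1,\varphi_1)$ be any norming pair, and take a chart for it whose unit dominates $u$. Denote its measure by $\nu_1$, its map by $h\mapsto\tilde h$, and its entire functions by $F_{1,w}$, $F_1=F_{1,x_1}$ and $G_1$. On the set $\Omega_+=\{\tilde u>0\}$, put $f=F_{1,x}/\tilde u$, which takes values in $\cK$. The map $h\mapsto\tilde h/\tilde u$ is a unital $*$-homomorphism from $C(K)$ to $L_\infty(\Omega_+)$. By the Stone--Weierstrass theorem, it sends $\kappa\mapsto\Theta(f_\kappa)$ to $\Theta(f)$ for every $\Theta\in C(\cK)$. Therefore
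\begin{equation}\label{test}
\varphi_1\big(y(v,\chi)\big)=\int_{\Omega_+}\tilde v\,\chi(f)\Big(\oint_{\partial D}z^l\,\frac{G_1(z)}{f^\#(z)}\,dz\Big)d\nu_1 .
\end{equation}
This applies in particular to $(x,\varphi)$ and the original chart, where $f=F$.

Let $g_{1,n}$ be the densities of the second chart. For $w$ such that $F_{1,w}$ is defined, put
$$m_w=\sum_{n\ge0}\frac{r^n}{n!}\,\big|\widetilde{T^nw}\big|,\qquad \Psi=\sum_{n\ge0}\frac{r^n}{n!}\,|g_{1,n}| .$$
Then $|F_{1,w}(z)|\le m_w$ and $|G_1(z)|\le\Psi$ for $|z|\le r$. Lemma \ref{basic}(2) gives
\begin{equation}\label{major}
\int m_w\Psi\,d\nu_1\le e^{2r\norm T}\norm w .
\end{equation}

\begin{lemma}\label{perturb}
Let $N$ be a measurable set. Assume that $G_1/F_1^\#$ has no pole in $\overline D$ at almost every point of $\Omega_+\setminus N$ at which $\chi(f)\neq0$ and $F_1\not\equiv0$. Then
$$\big|\varphi_1\big(y(v,\chi)\big)\big|\le C\norm{x_1-x}+C\int_N\tilde u\,\Psi\,d\nu_1 .$$
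\end{lemma}

\begin{proof}
Let $m=m_{x_1-x}$. The integrand in \eqref{test} is bounded in modulus by $C\tilde u\Psi$. This takes care of $N$, and it gives the bound $Cm\Psi$ on the set $\{m>\eta\tilde u/2\}$.

Consider one of the remaining points, with $\chi(f)\ne0$. On $\partial D$ we have $|f^\#|\ge\eta$ and $|F_1^\#/\tilde u-f^\#|\le m/\tilde u\le\eta/2$. Hence $F_1\not\equiv0$, and
$$\Big|\frac1{f^\#}-\frac{\tilde u}{F_1^\#}\Big|\le\frac{2m}{\eta^2\tilde u}\quad\text{on }\partial D .$$
By Cauchy's theorem, $\oint_{\partial D} z^lG_1/F_1^\#\,dz=0$. So the integrand is again bounded by $Cm\Psi$. It remains to apply \eqref{major}.
\end{proof}

By \eqref{sym}, $G/F^\#=G^\#/F$. Thus a pole can occur only at a common zero of $F$ and $F^\#$. The next lemma shows that common zeros can be separated at a linear rate. Given $k\ge0$ and $\gamma\in\{1,i\}$, put
$$f_\varepsilon=f+\varepsilon\gamma f^{(k)},\qquad \Delta_\varepsilon(f)=\min_{z\in\overline D}\max\{|f_\varepsilon(z)|,|f_\varepsilon^\#(z)|\}\qquad(\varepsilon>0).$$
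Each $\Delta_\varepsilon$ is continuous on $\cK$, so the set
$$\cC(D,\eta,k,\gamma)=\{f\in\cK(D,2\eta):\ \Delta_\varepsilon(f)\ge\eta\varepsilon\text{ for all }\varepsilon>0\}$$
is closed. We call a disc \emph{rational} if its radius and the coordinates of its centre are rational.

\begin{lemma}\label{separate}
Let $0\neq f\in\cK$ and $z_0\in\mathbb C$. Then $f\in\cC(D,\eta,k,\gamma)$ for some rational disc $D\ni z_0$, some rational $\eta>0$ and some $k,\gamma$.
\end{lemma}

\begin{proof}
Let $j$ be the smaller of the orders of $f$ and $f^\#$ at $z_0$. The functions $A=f/(z-z_0)^j$ and $B=f^\#/(z-z_0)^j$ are entire and do not both vanish at $z_0$. Since $Bf=Af^\#$, we have
\begin{equation}\label{bezout}
Bf_\varepsilon-Af_\varepsilon^\#=\varepsilon R,\qquad\text{where } R=\gamma Bf^{(k)}-\bar\gamma A\,(f^{(k)})^\# .
\end{equation}
As $f\ne0$, we can choose $k$ so that $Bf^{(k)}$ and $A(f^{(k)})^\#$ do not both vanish at $z_0$. Then $R(z_0)\neq0$ for at least one $\gamma\in\{1,i\}$. Take a rational disc $D\ni z_0$ such that $R$ has no zero in $\overline D$ and $f^\#$ has no zero on $\partial D$. By \eqref{bezout},
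$$\Delta_\varepsilon(f)\ge\varepsilon\,\frac{\min_{\overline D}|R|}{\max_{\overline D}(|A|+|B|)} .$$
So every sufficiently small $\eta$ will do.
\end{proof}

The following proposition is the key step.

\begin{proposition}\label{divide}
In every chart for every norming pair $(x,\varphi)$, the function $G/F^\#$ is entire at almost every point at which $F\not\equiv0$.
\end{proposition}

\begin{proof}
At points where $F^\#$ has no zero on $\partial D$, put
$$b_l=\oint_{\partial D}z^l\,\frac{G(z)}{F^\#(z)}\,dz .$$
If $b_l=0$ for all $l\ge0$, then $G/F^\#$ has no pole in $D$. We proceed in two steps.

\textbf{Step 1.} Assume that $x$ is a smooth point of some closed $T$-invariant subspace $E_0\subset E$. By Lemma \ref{separate} and countability, it suffices to fix $l$ and $\cC=\cC(D,\eta,k,\gamma)$, and to show that $b_l=0$ almost everywhere on $\{F\in\cC\}$. Suppose not. By Lemma \ref{basic}(1), there is $v$ with $|v|\le u$ and
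$$\beta:=\int_{\{F\in\cC\}}\hat v\,b_l\,d\nu>0 .$$
For $\varepsilon>0$, choose a continuous function $\chi_\varepsilon:\cK\to[0,1]$ which equals $1$ on $\cC$ and vanishes outside the open set
$$\{f\in\cK:\ |f^\#|>\eta\text{ on }\partial D,\ \ \Delta_\varepsilon(f)>\eta\varepsilon/2,\ \ \operatorname{dist}(f,\cC)<\varepsilon\}.$$
Put $y_\varepsilon=y(v,\chi_\varepsilon)$. Then $\norm{y_\varepsilon}\le C$. By \eqref{test} and dominated convergence, $\varphi(y_\varepsilon)\to\beta$ as $\varepsilon\to0$.

Fix $\delta\in(0,1)$, and put
$$w=\gamma(iT)^kx\in E_0,\qquad x_\varepsilon=x+\varepsilon(w+\delta y_\varepsilon).$$
For small $\varepsilon$, choose a norming pair $(x_\varepsilon,\varphi_\varepsilon)$. Every weak$^*$ cluster point of $\varphi_\varepsilon$ as $\varepsilon\to0$ is a support functional of $x$, and so agrees with $\varphi$ on $E_0$. Hence $\varphi_\varepsilon(w)\to\varphi(w)$. By \eqref{mono},
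$$\re\varphi_\varepsilon(w+\delta y_\varepsilon)\ge\re\varphi(w+\delta y_\varepsilon),$$
and therefore
\begin{equation}\label{lower}
\liminf_{\varepsilon\to0}\re\varphi_\varepsilon(y_\varepsilon)\ge\beta .
\end{equation}

To get an upper bound, take $(x_1,\varphi_1)=(x_\varepsilon,\varphi_\varepsilon)$ and a chart for it whose unit dominates $u$. The function $F_{1,y_\varepsilon}$ is defined, because $y_\varepsilon$ is a linear combination of $x_\varepsilon$, $x$ and $T^kx$. On $\Omega_+$ we have
$$F_1/\tilde u=f_\varepsilon+\varepsilon\delta\,F_{1,y_\varepsilon}/\tilde u .$$
Let $N=\{\delta m_{y_\varepsilon}>\eta\tilde u/2\}$. Outside $N$, the last term is at most $\eta\varepsilon/2$ in modulus for $|z|\le r$. If in addition $\chi_\varepsilon(f)\ne0$, then $\Delta_\varepsilon(f)>\eta\varepsilon/2$, so $F_1$ and $F_1^\#$ have no common zero in $\overline D$. By \eqref{sym}, $G_1/F_1^\#$ then has no pole in $\overline D$. Moreover, by \eqref{major},
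$$\int_N\tilde u\,\Psi\,d\nu_1\le\frac{2\delta}{\eta}\int m_{y_\varepsilon}\Psi\,d\nu_1\le C\delta .$$
Lemma \ref{perturb} now gives $|\varphi_\varepsilon(y_\varepsilon)|\le C\norm{x_\varepsilon-x}+C\delta$. Together with \eqref{lower}, this yields $\beta\le C\delta$. Since $C$ does not depend on $\delta$, we have reached a contradiction.

\textbf{Step 2.} Let $(x,\varphi)$ be arbitrary. By countability, it suffices to fix $D,\eta,l$ and to show that $b_l=0$ almost everywhere on $\{F\in\cK(D,2\eta)\}$. Suppose not. Choose a continuous function $\chi:\cK\to[0,1]$ which equals $1$ on $\cK(D,2\eta)$ and vanishes outside $\cK(D,\eta)$. By \eqref{test} and Lemma \ref{basic}(1), some test vector $y=y(v,\chi)$ satisfies $\beta:=\varphi(y)>0$.

Let $E_0$ be the closed span of the vectors $T^nx$ and $T^ny$, $n\ge0$. It is separable and $T$-invariant. By Mazur's theorem, there are smooth points $x_\varepsilon$ of $E_0$ with
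$$\norm{x_\varepsilon-x-\varepsilon y}\le\varepsilon^2 .$$
Let $(x_\varepsilon,\varphi_\varepsilon)$ be norming pairs of $E$. By \eqref{mono}, $\re\varphi_\varepsilon(y)\ge\beta-2\varepsilon$. On the other hand, Step 1 applies to every chart for $(x_\varepsilon,\varphi_\varepsilon)$. So Lemma \ref{perturb}, with $N=\emptyset$, gives $|\varphi_\varepsilon(y)|\le C\norm{x_\varepsilon-x}\to0$. This is a contradiction.
\end{proof}

We can now prove the main result of this section.

\begin{proof}[Proof of Theorem \ref{Theorem2}]
Let $(x,\varphi)$ be a norming pair with $\norm x=1$. Take a canonical chart for it, built from $u$ and $\psi$.

We claim that the same measure space carries a chart, with unit $\psi$, for the norming pair $(\varphi,x)$ of $E^*$ and the operator $T^*$. For $\theta\in(X^*)_\psi$, let $\hat\theta\in L_\infty(\nu)$ be the density of the restriction of $\theta$ to $X_u=C(K)$. Then $\hat\psi=1$. The map $\theta\mapsto\hat\theta$ preserves the modulus, because $X_u$ is an ideal. Its range contains every $k\in C(K)$, since the functional $h\mapsto\psi(kh)$ on $X_u$ has a Hahn--Banach extension to $X$ dominated by $\norm k_\infty\psi(|\cdot|)$. Finally, $|\varphi T^nP|\le c^n\psi$, and
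$$(T^{*n}P^*\theta)(x)=\theta(T^nx)=\int\hat\theta\;\widehat{T^nx}\,d\nu .$$
This proves the claim. In the new chart, the roles of $F(z)$ and $G(z)$ are played by $G(-z)$ and $F(-z)$, respectively.

Apply Proposition \ref{divide} to both charts. At almost every point at which neither $F$ nor $G$ vanishes identically, both $G/F^\#$ and $F/G^\#$ are entire. For real $t$, we have
$$\int|F(t)|\,d\nu=\psi(|e^{itT}x|)\le\norm\psi,\qquad\int|G(t)|\,d\nu\le\norm u ,$$
the second bound coming from Lemma \ref{basic}(2). By Fubini's theorem, the integrability condition of Lemma \ref{entire} holds almost everywhere. Hence, at almost every point, either $F\equiv0$, or $G\equiv0$, or $G=\rho F^\#$ with $\rho>0$. In each case $F'(0)G'(0)\ge0$. Therefore
$$\varphi(T^2x)=\int\widehat{Tx}\;g_1\,d\nu=\int F'(0)G'(0)\,d\nu\ge0 ,$$
and $T^2$ is hermitian.

If $S,T\in H(E)$, then $ST+TS=(S+T)^2-S^2-T^2$ and $i(ST-TS)$ are hermitian, so $ST\in\cA(E)$. Thus $\cA(E)$ is a unital Banach algebra spanned by its hermitian elements. The Vidav--Palmer theorem completes the proof.
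\end{proof}

\section{Contractive projections}

We treat dual spaces and order continuous spaces together. Let $P$ be a contractive projection on a complex Banach lattice $X$, let $Y=P(X)$, and let $\Gamma$ be a subspace of $Y^*$ such that $\norm y=\sup\{|\gamma(y)|:\gamma\in\Gamma,\ \norm\gamma\le1\}$ for all $y\in Y$. Let $\sigma$ be the topology on $B(Y)$ induced by the functionals $a\mapsto\gamma(ay)$, where $y\in Y$ and $\gamma\in\Gamma$. By Theorem \ref{Theorem2}, $\cA=\cA(Y)$ is a $C^*$-algebra. Up to and including Proposition \ref{lattice}, we make two assumptions.
\begin{enumerate}
\item[(A)] $X$ is Dedekind complete, and $\gamma P$ is order continuous on $X$ for every $\gamma\in\Gamma$.
\item[(B)] The unit ball of $\cA$ is relatively $\sigma$-compact in $B(Y)$.
\end{enumerate}
Note that (B) is automatic when $Y$ is the dual of $\Gamma$, by Tychonoff's theorem.

\begin{lemma}\label{wstar}
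The algebra $\cA$ is a von Neumann algebra, and the functionals $a\mapsto\gamma(ay)$ are normal. The formula $\Phi(g)=Pg|_Y$ defines a unital positive map $\Phi:Z(X)\to\cA$. If $s_n\uparrow s$ are band projections, then $\Phi(s_n)\uparrow\Phi(s)$.
\end{lemma}

\begin{proof}
The operator norm is $\sigma$-lower semicontinuous. A self-adjoint contraction $h\in\cA$ satisfies $\norm{1+ith}\le(1+t^2)^{1/2}$ for real $t$. This inequality passes to $\sigma$-limits, so such limits are hermitian. Passing to real and imaginary parts and using (B), we see that the ball of $\cA$ is $\sigma$-closed, and hence $\sigma$-compact. Now apply (V1).

If $g\in Z(X)$ is self-adjoint, then $\norm{1+it\Phi(g)}\le\norm{1+itg}=1+O(t^2)$, so $\Phi(g)$ is hermitian. Thus $\Phi$ is a unital contraction between $C^*$-algebras, and so it is positive. The last assertion follows from (A).
\end{proof}

For $y\in Y$, the set $\{a\in\cA:ay=0\}$ is a weak$^*$ closed left ideal. Hence there is a projection $q_y\in\cA$, the \emph{support} of $y$, such that
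\begin{equation}\label{supp}
ay=0\iff aq_y=0\qquad(a\in\cA).
\end{equation}
In particular, $q_yy=y$. Let $s_y\in Z(X)$ be the projection onto the band generated by $y$. Since $\Phi(s_y)y=y$, we have $\Phi(s_y)q_y=q_y$.

Given $y,y_1\in Y$, let $s_n$ be the projection onto the band generated by $(n|y|-|y_1|)^+$. Then $s_n\uparrow s_y$ and $|s_ny_1|\le n|y|$. So $s_ny_1=g_ny$ for some $g_n\in Z(X)$. Applying $P$, we obtain
\begin{equation}\label{depend}
\Phi(s_n)y_1=\Phi(g_n)y,\qquad s_n\uparrow s_y .
\end{equation}

\begin{lemma}\label{abelian}
Let $y\in Y$ and $q=q_y$. For every projection $e\le q$ in $\cA$, there is a band projection $s$ with $\Phi(s)q=e$. The algebra $q\cA q$ is commutative.
\end{lemma}

\begin{proof}
Let $s=s_{ey}$. Then $(\Phi(s)e-e)y=0$, so $\Phi(s)e=e$ by \eqref{supp}. Apply \eqref{depend} to the vectors $ey$ and $(q-e)y$. We get $s_n\uparrow s$ and $g_n\in Z(X)$ with $\Phi(s_n)(q-e)y=\Phi(g_n)ey$. By \eqref{supp},
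$$\Phi(s_n)(q-e)=\Phi(g_n)e .$$
Multiplying on the right by $q-e$ gives $\Phi(s_n)(q-e)=0$. Hence $\Phi(s)(q-e)=0$, and so $\Phi(s)q=e$.

Let $e,e'\le q$ be projections, and let $s,s'$ be the corresponding band projections. The positive contraction $q\Phi(ss')q$ is dominated by both $e$ and $e'$, and hence by $e\wedge e'$. The same holds if we replace $(s,e)$ by $(1-s,q-e)$, or $(s',e')$ by $(1-s',q-e')$, or both. Adding the four inequalities, we get
$$q\le e\wedge e'+e\wedge(q-e')+(q-e)\wedge e'+(q-e)\wedge(q-e') .$$
The four projections on the right are orthogonal and lie under $q$, so equality holds. Thus $e$ and $e'$ commute.
\end{proof}

The next proof is a variant of the classical representation of cyclic Banach $C(K)$-modules as Banach lattices (see \cite[Chapter V]{Sch}).

\begin{proposition}\label{lattice}
The space $Y$ is isometric to a complex Banach lattice. More precisely, there are a commutative von Neumann subalgebra $\cD=L_\infty(\Sigma)$ of $\cA$ and an injective $\cD$-linear map $\Lambda:Y\to L_0(\Sigma)$. The range of $\Lambda$ is an order ideal, on which the norm of $Y$ is a lattice norm.
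\end{proposition}

\begin{proof}
Fix $0\ne y\in Y$ and put $q=q_y$. By Lemma \ref{abelian}, $q\cA q=L_\infty(\Sigma_y)$, where $\Sigma_y$ is a disjoint union of finite measure spaces. By \eqref{supp}, the map $d\mapsto dy$ is injective on this algebra.

Let $y_1\in qY$. By \eqref{depend}, $c_ny_1=q\Phi(g_n)q\,y$, where $c_n=q\Phi(s_n)q\uparrow q$. The projections $e_n=1_{(1/2,\infty)}(c_n)$ increase to $q$, and $c_n$ is invertible on $e_n$. Hence
$$e_ny_1=d_ny\qquad\text{for some } d_n\in q\cA q .$$
By the injectivity just noted, $e_nd_m=d_n$ for $m\ge n$. So there is a unique $\Lambda_y(y_1)\in L_0(\Sigma_y)$ with $e_n\Lambda_y(y_1)=d_n$ for all $n$. For the same reason, every relation $ey_1=dy$ with $e,d\in q\cA q$ implies $e\Lambda_y(y_1)=d$. It follows that $\Lambda_y:qY\to L_0(\Sigma_y)$ is well defined and $q\cA q$-linear. If $\Lambda_y(y_1)=0$, then $e_ny_1=0$ for all $n$, and $y_1=0$ by normality.

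Choose a maximal family of nonzero vectors $y_i$ whose supports $q_i$ are mutually orthogonal. Then $\sum_iq_i=1$, since a nonzero vector in the range of $1-\sum_iq_i$ could be added to the family. Let $\cD=\bigoplus_iq_i\cA q_i=L_\infty(\Sigma)$, where $\Sigma$ is the disjoint union of the spaces $\Sigma_{y_i}$. Put
$$\Lambda y=\big(\Lambda_{y_i}(q_iy)\big)_i,\qquad y\in Y .$$
This map is $\cD$-linear, and it is injective by normality.

Suppose that $f\in L_0(\Sigma)$ and $|f|\le|\Lambda y|$. Then $f=d\,\Lambda y=\Lambda(dy)$ for some $d\in\cD$ with $\norm d\le1$, and $\norm{dy}\le\norm y$. This proves the last assertion.
\end{proof}

We obtain the first part of Theorem \ref{Theorem1} in a slightly stronger form. Let $k_E:E\to E^{**}$ be the canonical embedding.

\begin{cor}\label{dual}
Let $E$ be a Banach space. Suppose that $k_E=\beta\alpha$, where $\alpha:E\to X_0$ and $\beta:X_0\to E^{**}$ are contractions and $X_0$ is a complex Banach lattice. Then $E^*$ is isometric to a complex Banach lattice.
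\end{cor}

\begin{proof}
The contractions $\iota=\beta^*k_{E^*}:E^*\to X_0^*$ and $\alpha^*:X_0^*\to E^*$ satisfy $\alpha^*\iota=\mathrm{id}$. Hence $\iota$ identifies $Y=E^*$ with the range of the contractive projection $P=\iota\alpha^*$ on $X=X_0^*$. Take $\Gamma=E$. For $\gamma\in E$, the functional $\gamma P$ is evaluation at $\alpha\gamma\in X_0$. So (A) and (B) hold, and Proposition \ref{lattice} applies.
\end{proof}

For the second part, we need to verify (B) for the weak operator topology.

\begin{lemma}\label{wcompact}
Let $E$ be the range of a contractive projection $P$ on a complex Banach lattice $X$ with order continuous norm. For every $x\in E$, the set $\{ax:a\in\cA(E),\ \norm a\le1\}$ is relatively weakly compact.
\end{lemma}

\begin{proof}
Assumptions (A) and (B) hold for the projection $P^{**}$ on $X^{**}$, with $Y=E^{**}$ and $\Gamma=E^*$. We work in the von Neumann algebra $\cA=\cA(E^{**})$ and put $q=q_x$.

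Let $e_n\le q$ be orthogonal projections. By Lemma \ref{abelian}, $e_n=\Phi(s_n)q$ for some band projections $s_n$ on $X^{**}$. Put $t_n=s_n\prod_{m<n}(1-s_m)$. The positive element $q\Phi(s_n-t_n)q$ is dominated by both $e_n$ and $\sum_{m<n}e_m$, so it is zero. Hence $\Phi(s_n-t_n)q=0$ and $e_nx=P^{**}t_nx$. The vectors $t_nx$ are disjoint and dominated by $|x|$, and they lie in the ideal $X$. So $\norm{e_nx}\to0$.

It follows that, for projections $q\ge e_n\downarrow0$, the sequence $(e_nx)$ is norm Cauchy. Its weak$^*$ limit is zero, so again $\norm{e_nx}\to0$.

Now let $p_n\downarrow0$ be arbitrary projections in $\cA$. The elements $b_n=(qp_nq)^{1/2}$ decrease to zero in the commutative algebra $q\cA q$. Given $\varepsilon>0$, the projections $e_n=1_{(\varepsilon,\infty)}(b_n)$ also decrease to zero. The polar decomposition of $p_nq$ gives
$$\norm{p_nx}\le\norm{b_nx}\le\varepsilon\norm x+\norm{e_nx}.$$
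Thus $\norm{p_nx}\to0$. By (V2), the operator $E^*\to\cA_*$ which sends $\gamma$ to the functional $a\mapsto\langle ax,\gamma\rangle$ is weakly compact. So is its adjoint $\cA\to E^{**}$, $a\mapsto ax$. It remains to note that $a^{**}\in\cA$ for all $a\in\cA(E)$, and that $E$ is weakly closed in $E^{**}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem1}]
Let $P$ be the given projection. Part (1) follows from Corollary \ref{dual}, with $\alpha$ the inclusion of $E$ in $X$ and $\beta=k_EP$.

Assume that $X$ has order continuous norm. Take $Y=E$ and $\Gamma=E^*$. Then (A) holds, and (B) follows from Lemma \ref{wcompact} and Tychonoff's theorem. By Proposition \ref{lattice}, $E$ is isometric to a Banach lattice. In this lattice, the order interval $[0,y]$ is the set $\{dy:d\in\cD,\ 0\le d\le1\}$. This set is weakly compact, so the norm is order continuous.

Finally, assume that $E$ contains no copy of $c_0$. We reduce to the previous case by a renorming of Figiel, Johnson and Tzafriri \cite{FJT}. Put
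$$p(h)=\sup\{\norm{Pk}:\ |k|\le|h|\},\qquad h\in X .$$
By the Riesz decomposition property, $p$ is a lattice seminorm. Also $\norm{Ph}\le p(h)\le\norm h$. Hence $E$ is isometric to a contractively complemented subspace of the Banach lattice $X_1$ obtained by completing $X/\ker p$.

Let $0\le h_n\uparrow$ be order bounded in $X$, and let $|k_n|\le h_{n+1}-h_n$. The series $\sum_nk_n$ is weakly unconditionally Cauchy. By the Bessaga--Pe{\l}czy\'nski theorem, $\sum_nPk_n$ converges, so $\norm{Pk_n}\to0$. The same holds for every subsequence of $(h_n)$, so $(h_n)$ is $p$-Cauchy.

Now let $0\le\xi_n\uparrow$ be bounded by $\xi$ in $X_1$, and let $\varepsilon>0$. Choose $h,k_n\in X_+$ with $p(\xi-h)<\varepsilon$ and $p(\xi_n-k_n)<2^{-n}\varepsilon$. The sequence $h_n=(k_1\vee\dots\vee k_n)\wedge h$ is increasing and order bounded in $X$, and $p(\xi_n-h_n)\le2\varepsilon$. Hence $(\xi_n)$ is Cauchy, and $X_1$ has order continuous norm. This completes the proof.
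\end{proof}

\section{Local unconditional structure}\label{s:lust}

Following Gordon and Lewis \cite{GL}, we say that $E$ has \emph{local unconditional structure with constant one} if the following holds. For every finite-dimensional subspace $V\subset E$ and every $\varepsilon>0$, there are a finite-dimensional complex Banach lattice $U$ and operators $A:V\to U$ and $B:U\to E$ such that $BA$ is the inclusion of $V$ and $\norm A\norm B\le1+\varepsilon$. It is known that this is equivalent to the existence of a contractive factorization of $k_E$ through a Banach lattice (see \cite{FJT} and \cite[Chapter 17]{DJT}). We can now identify these spaces.

\begin{cor}\label{lust}
For a complex Banach space $E$, the following statements are equivalent.
\begin{enumerate}
\item $E$ has local unconditional structure with constant one.
\item $E^*$ is isometric to a complex Banach lattice.
\item $E^{**}$ is isometric to a complex Banach lattice.
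\end{enumerate}
If some ultrapower of $E$ is isometric to a complex Banach lattice, then these statements hold. If $E$ is reflexive, then they hold exactly when $E$ itself is isometric to a complex Banach lattice.
\end{cor}

\begin{proof}
By the equivalence just quoted and Corollary \ref{dual}, (1) implies (2). Clearly, (2) implies (3). If (3) holds, then $k_E$ factors contractively through the lattice $E^{**}$, which gives (1). The map $k_E$ also factors contractively through every ultrapower of $E$, by means of the diagonal embedding and the weak$^*$ limit. The last assertion follows from (3).
\end{proof}

\section{Final remarks}

\begin{remark}
We record two special cases of Theorem \ref{Theorem1}.
\begin{enumerate}
\item Let $X$ have a $1$-unconditional basis, with coordinate projections $s_k$. The operators $\Phi(s_k)$ have rank at most one, and their sum is $1$. If $0\neq e\le q_i$ is a projection, with $q_i$ as in the proof of Proposition \ref{lattice}, then some $e\Phi(s_k)e$ is a positive element of $\cD$ of rank one. Hence $\cD$ is atomic, and $E$ has a $1$-unconditional basis. This is the theorem of Kalton and Wood \cite{KW}.
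\item Let $S$ be any contraction on a reflexive complex Banach lattice. By the mean ergodic theorem, the fixed point space of $S$ is contractively complemented. Hence it is isometric to a Banach lattice.
\end{enumerate}
\end{remark}

By \cite{BFL}, complex scalars are essential in Theorem \ref{Theorem1}. The following well-known space shows that the assumptions in part (2) cannot be omitted, even for separable lattices. We include a short proof.

\begin{example}\label{exam}
Let $S^3$ be the unit sphere of $\mathbb C^2$, and let
$$E=\{f\in C(S^3):\ f(\lambda\omega)=\lambda f(\omega)\text{ for all }\lambda\in\mathbb T,\ \omega\in S^3\}.$$
Then $E$ is contractively complemented in $C(S^3)$, but it is not isometric to a Banach lattice.
\end{example}

\begin{proof}
The projection is $Pf(\omega)=\int_{\mathbb T}\bar\lambda f(\lambda\omega)\,d\lambda$. Since $\lambda\delta_\omega=\delta_{\lambda\omega}$ on $E$, every extreme point of the dual ball is an evaluation $\delta_\omega$. Since $U(2)$ acts transitively on $S^3$, all evaluations are extreme. If $\omega'\notin\mathbb T\omega$, then Tietze's theorem followed by $P$ gives $\norm{\delta_\omega-\delta_{\omega'}}=2$.

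Suppose that $E$ is a Banach lattice for some order. Write $\delta_\omega=e^{ig}|\delta_\omega|$ with $g\in Z(E^*)$ self-adjoint. The path $t\mapsto e^{-itg}\delta_\omega$ is norm continuous and consists of extreme points, so it stays in $\mathbb T\delta_\omega$. Hence the compact set $\{\omega:\delta_\omega\ge0\}$ meets every circle $\mathbb T\omega$ in exactly one point. This gives a continuous section of the Hopf fibration $S^3\to S^2$, which is impossible.
\end{proof}

\begin{remark}
Theorem \ref{Theorem1} identifies $E$ as a Banach space. It does not describe how $E$ sits inside $X$. In particular, $E$ need not be a sublattice, as arbitrary closed subspaces of $L_2$ show. Our arguments also leave open whether every contractively complemented subspace of a separable complex Banach lattice is \emph{isomorphic} to a Banach lattice. By Theorem \ref{Theorem1}, a counterexample would have to contain $c_0$, and its dual would be isometric to a Banach lattice.
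\end{remark}

\end{document}
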